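\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\G}{\mathbb{G}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{{\bf 1}}
\newcommand{\mm}{\boldsymbol{m}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}[section]

\title{\LARGE\bf Failure of De Giorgi's regularity theorem\\ in Carnot groups of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that almost everywhere regularity of perimeter minimizers fails in sub-Riemannian manifolds of step two, even in the topological sense. In an explicit step-2 Carnot group of dimension $21$ we construct minimizers whose boundary is not a topological manifold at any point of a closed set carrying almost all of the perimeter. The blowup at each of these points is nevertheless a vertical halfspace. We also construct a singular entire minimizer whose boundary lies between two parallel vertical hyperplanes. The singularities are modeled on a cubic cone in $\R^{2k+1}$, $k\geq2$, which is minimizing exactly when $k\geq 9$. The counterexamples exist, for every left invariant metric, in a class of groups that contains all free Carnot groups of rank at least $11$ and step at least $2$.
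\end{abstract}

\tableofcontents

\section{Introduction}

De Giorgi's solution of the Plateau problem rests on two theorems. The first \cite{DG55} says that a set $E\subset\R^n$ of finite perimeter blows up to a halfspace at each point of its reduced boundary, and that these points carry all of the perimeter. The second \cite{DG61} says that, if $E$ minimizes the perimeter, then $\partial E$ is an analytic hypersurface near each such point. In particular, the singular set of a minimizer is closed and has zero perimeter.

The first theorem has been carried over to sub-Riemannian geometry. Franchi, Serapioni and Serra Cassano proved it in Heisenberg groups and in all Carnot groups of step $2$ \cite{FSSC01,FSSC03}. Ambrosio, Ghezzi and Magnani \cite{AGM} developed the theory of perimeter on sub-Riemannian manifolds, and obtained the blowup theorem wherever the tangent cone is a group of step $2$. In groups of arbitrary step, following the work of Ambrosio, Kleiner and Le Donne \cite{AKL}, Verzellesi \cite{Ver} has recently shown that the blowup is a vertical halfspace almost everywhere.

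The second theorem leads to the regularity problem for minimizers of the horizontal perimeter, one of the main problems of the subject (see the survey \cite{SC}). Lipschitz approximations and height estimates, which are the opening steps of the Euclidean proof, were established in Heisenberg groups in \cite{Monti,MS,MV}. The Lipschitz approximation was extended in \cite{PSV} to a class of step-2 groups called plentiful. Smoothness cannot be expected in general, since in the first Heisenberg group there are minimizers which are only Lipschitz, or have a discontinuous horizontal normal \cite{CHY,NGR,Pauls,Rit}. Those examples are continuous graphs, however. They are compatible with the natural substitute for De Giorgi's theorem, namely that a minimizing boundary is an intrinsic Lipschitz graph, or at least a topological hypersurface, outside a closed set of zero perimeter.

We prove that even this last statement is false, and that it is false in step $2$, where the blowup theorem holds at every point of the reduced boundary. The basic example is $\R\times\R^k\times\R^k$, with $k\geq10$, coordinates $(x,y,w)$, Lebesgue measure and orthonormal frame
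\begin{equation}\label{frame}
X=\partial_x+\sum_{j=1}^k y_j\,\partial_{w_j},\qquad Y_j=\partial_{y_j},\quad j=1,\dots,k.
\end{equation}
Write $\Sing(E)$ for the set of points near which $\partial E$ is not a topological hypersurface. For each $\eta>0$ we find a perimeter minimizer $E$ in a neighborhood of the closed unit ball such that
\begin{equation}\label{mainintro}
P\bigl(E,\Sing(E)\cap B_1\bigr)>(1-\eta)\,P(E,B_1).
\end{equation}
The height and the excess of $E$ can be made as small as we wish. We also find a minimizer in the whole space which satisfies
\begin{equation}\label{slabintro}
\{x>1\}\subset E\subset\{x\geq-1\}
\end{equation}
and is singular along a segment. Its rescalings converge to a halfspace while remaining singular at the origin, so that no $\eps$-regularity theorem can hold. The full statement is Theorem~\ref{thm:main}. It applies to any Carnot group whose first layer contains a hyperplane $\mathfrak h$ such that $[\mathfrak h,\mathfrak h]$ has codimension at least $10$ in the second layer. It does not apply to Heisenberg groups, and we do not know the least codimension for which its conclusion holds.

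The singularities are modeled on the cone
$$
C=\{y\cdot w>0\},
$$
which is defined by a cubic polynomial in exponential coordinates. For $k\geq2$ we show that $C$ is minimizing if and only if $k\geq9$ (Theorem~\ref{thm:cone}). Singular minimizing cones exist in Euclidean spaces too \cite{BDG}. The new phenomenon is that this one can be hidden inside an arbitrarily flat minimizer. The reason is that the smaller cone
$$
S^+=\bigl\{x>0,\ \ 4x^2|y|\,(y\cdot w)>|w|^3\bigr\}
$$
is a barrier for the minimal surface equation when $k\geq10$ (Proposition~\ref{prop:barrier}). This set lies in the halfspace $\{x>0\}$, but its blowup at any point of the positive $x$-axis is all of $C$. Its mirror image $S^-$ lies in $\{x<0\}$ and outside $C$. The two barriers can therefore be pushed past each other along the $x$-axis without meeting. A minimizer which separates them must have a singularity of type $C$ along the segment where they interlock, and this gives \eqref{slabintro}.

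To reach \eqref{mainintro} we use a second feature of \eqref{frame}: a set $\{x>f(w)\}$, where $f$ has small Lipschitz constant, locally has constant horizontal normal. The existence of such sets in degenerate directions is known, and the groups in which they do not exist are characterized in \cite{LNPV}. Used as barriers, they force the boundary to contain the part of $\{x=0\}$ lying over a prescribed closed nowhere dense set of values of $w$. We place infinitely many small interlocked pairs in the gaps of that set. To check that our sets are barriers we use subcalibrations, as in the proof of the minimality of the Simons cone by De Philippis and Paolini \cite{DPP}.

Section~\ref{sec:prel} collects the facts on minimizers and barriers that we need. Section~\ref{sec:groups} introduces the relevant class of groups and contains the computations for $C$ and $S^\pm$. The main theorem is stated and proved in Section~\ref{sec:main}.

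\section{Preliminaries}\label{sec:prel}

\subsection{Basic notation and notions}

\noindent{\bf Carnot groups.} We denote by $\G$ a Carnot group of topological dimension $n$, with stratified Lie algebra $V_1\oplus V_2\oplus\cdots$, dilations $\delta_\rho$, Haar measure $\mm$ and homogeneous dimension $Q$. A scalar product on $V_1$ is fixed, and $B_\rho(g)$ is the open Carnot--Carath\'eodory ball. We omit the center when it is the identity. Given an orthonormal basis $X_1,\dots,X_m$ of $V_1$, we set $\nabla_Hu=\sum_i(X_iu)X_i$ and $\ddiv\sum_i\xi_iX_i=\sum_iX_i\xi_i$.

\smallskip\noindent{\bf Perimeter.} All sets are Borel. A set $E$ has locally finite perimeter in an open set $\Omega$ if the distribution $D\Id_E=(X_1\Id_E,\dots,X_m\Id_E)$ is a Radon measure in $\Omega$. We then write $P(E,\cdot)=|D\Id_E|$ and $D\Id_E=\nu_EP(E,\cdot)$, and regard the inner normal $\nu_E$ as a unit vector of $V_1$. This is the perimeter of \cite{AGM} for the left invariant structure on $\G$.

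We use freely the locality and the lower semicontinuity of the perimeter, the $L^1_{\rm loc}$ compactness of families with locally bounded perimeter, the coarea formula $|Du|(U)=\int P(\{u>\tau\},U)\,d\tau$, and the inequality
\begin{equation}\label{submod}
P(E\cup F,U)+P(E\cap F,U)\leq P(E,U)+P(F,U),
\end{equation}
see \cite{FSSC96,GN,Mir}. If $E$ has locally finite Euclidean perimeter in some smooth coordinates, then $D\Id_E$ is given by the Euclidean Gauss--Green formula. In particular, $P(E,\cdot)$ then vanishes on submanifolds of codimension at least $2$.

\smallskip\noindent{\bf Boundaries.} Let $E^+$ be the set of points of $\Omega$ having a neighborhood contained in $E$ up to a null set, and define $E^-$ in the same way with the complement of $E$. These are disjoint open sets, and we put
$$
\partial E=\Omega\setminus(E^+\cup E^-).
$$
Thus $\partial E$ does not change if $E$ is modified on a null set. The reduced boundary $\cF E$ consists of the points $g$ in the support of $P(E,\cdot)$ at which $D\Id_E(B_\rho(g))/P(E,B_\rho(g))$ converges to a unit vector as $\rho\downarrow0$. We say that $F$ is \emph{the blowup} of $E$ at $g$ if $\delta_{1/\rho}(g^{-1}E)\to F$ in $L^1_{\rm loc}(\G)$ as $\rho\downarrow0$.

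\begin{definition}[Singular set]
We denote by $\Sing(E)$ the set of points of $\partial E$ which have no open neighborhood in $\partial E$ homeomorphic to $\R^{n-1}$.
\end{definition}

The set $\Sing(E)$ is closed in $\Omega$. Smooth hypersurfaces, intrinsic $C^1$ hypersurfaces and intrinsic Lipschitz graphs of codimension one are all topological hypersurfaces. So $\Sing(E)$ is contained in the singular set for each of these notions of regularity.

\subsection{Perimeter minimizers}

\begin{definition}[Minimizer]
A set $E$ of locally finite perimeter in $\Omega$ is a \emph{minimizer} in $\Omega$ if $P(E,U)\leq P(F,U)$ whenever $U\Subset\Omega$ is open and $(E\triangle F)\cap\Omega\Subset U$.
\end{definition}

The lemmas of this subsection and the next are the horizontal versions of standard Euclidean facts. We include their short proofs.

\begin{lemma}[Compactness]\label{lem:comp}
Let $E_i$ be minimizers in open sets $\Omega_i$, and assume that each compact subset of $\Omega$ lies in $\Omega_i$ for large $i$. Then $(E_i)$ is relatively compact in $L^1_{\rm loc}(\Omega)$. If $E_i\to E$, then $E$ is a minimizer in $\Omega$ and $P(E_i,\cdot)\to P(E,\cdot)$ weakly.

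If moreover $\overline B_1\subset\Omega$ and $E$ is a vertical halfspace $H$ through the identity, with inner normal $X$, then
\begin{equation}\label{excess}
P(E_i,B_1)\to P(H,B_1)>0,\qquad\int_{B_1}|\nu_{E_i}-X|^2\,dP(E_i,\cdot)\to0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C^\infty_c(\Omega;[0,1])$, and let $F$ have locally finite perimeter. For $0<\tau<1$, the superlevel sets $\{u>\tau\}$ of $u=\chi\Id_F+(1-\chi)\Id_{E_i}$ agree with $E_i$ outside the support of $\chi$. By minimality, the coarea formula and the Leibniz rule, for large $i$ we get
\begin{equation}\label{cutoff}
\int\chi\,dP(E_i,\cdot)\leq\int\chi\,dP(F,\cdot)+\int_{E_i\triangle F}|\nabla_H\chi|\,d\mm.
\end{equation}
The choice $F=\emptyset$ bounds the perimeters locally, which gives compactness. If $E_i\to E$, the choice $F=E$ and lower semicontinuity give the weak convergence. If $E\triangle F\Subset U\Subset\Omega$, take $\chi$ supported in $U$ and equal to $1$ near the closure of $E\triangle F$. In the limit \eqref{cutoff} becomes $\int\chi\,dP(E,\cdot)\leq\int\chi\,dP(F,\cdot)$. The two measures agree where $\chi<1$, so $E$ is a minimizer.

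Finally, $P(H,B_\rho)$ is a positive multiple of $\rho^{Q-1}$, so $P(H,\partial B_1)=0$. This gives the first limit in \eqref{excess}. The second holds because the nonnegative measures $|\nu_{E_i}-X|^2P(E_i,\cdot)=2\bigl(P(E_i,\cdot)-X\Id_{E_i}\bigr)$ converge weakly to $0$.
\end{proof}

\subsection{Barriers and subcalibrations}

\begin{definition}[Barrier]\label{def:barrier}
A set $A$ is a \emph{barrier} in $\Omega$ if
$$
P(F\cup A,U)\leq P(F,U)
$$
whenever $U\Subset\Omega$ is open, $P(F,U)<\infty$ and $(A\setminus F)\cap U\Subset U$.
\end{definition}

Taking for $F$ the complement of a small coordinate ball, we see that a barrier has locally finite perimeter. Left translations preserve barriers. \emph{A countable union of barriers is a barrier}: one adds them to $F$ one at a time and uses lower semicontinuity.

\begin{lemma}[Separation]\label{lem:sep}
Let $A^+$ and $A^-$ be barriers in $\Omega$ with $A^+\cap A^-\cap\Omega=\emptyset$. Then there is a minimizer $E$ in $\Omega$ with $A^+\cap\Omega\subset E\subset\Omega\setminus A^-$.
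\end{lemma}

\begin{proof}
We may assume that $A^\pm\subset\Omega$. Exhaust $\Omega$ by open sets $\Omega_i\Subset\Omega_{i+1}$. Let $E_i$ minimize $P(\cdot,\Omega_{i+1})$ among the sets which lie between $A^+$ and $\Omega\setminus A^-$ and agree with $A^+$ outside $\Omega_i$. This class contains $A^+$, and the direct method applies.

Let $F\triangle E_i\Subset\Omega_i$. Then $F'=(F\cup A^+)\setminus A^-$ belongs to the class. Both $A^+\setminus F$ and $A^-\cap(F\cup A^+)$ are contained in $F\triangle E_i$. We may therefore apply the barrier property of $A^-$ to the complement of $F\cup A^+$, and that of $A^+$ to $F$:
$$
P(E_i,\Omega_{i+1})\leq P(F',\Omega_{i+1})\leq P(F\cup A^+,\Omega_{i+1})\leq P(F,\Omega_{i+1}).
$$
So $E_i$ is a minimizer in $\Omega_i$. A limit given by Lemma~\ref{lem:comp}, modified on a null set, has the required properties.
\end{proof}

\begin{lemma}[Subcalibration]\label{lem:subcal}
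Let $A$ have locally finite Euclidean perimeter, and let $N\subset\G$ be empty or a closed submanifold of codimension at least $2$. Let $\xi$ be a smooth horizontal vector field on an open set containing $(\overline A\cap\Omega)\setminus N$. Assume that $|\xi|\leq1$, that $\ddiv\xi\geq0$, and that $\xi=\nu_A$ at $P(A,\cdot)$-almost every point of $\Omega$. Then $A$ is a barrier in $\Omega$.
\end{lemma}

\begin{proof}
Take $U$ and $F$ as in Definition~\ref{def:barrier}. By the assumption on the codimension, there are smooth functions $0\leq\chi_i\leq1$ which vanish near $N$, tend to $1$ outside $N$, and satisfy $\int_U|\nabla_H\chi_i|\,d\mm\to0$. The field $\chi_i\xi$ is smooth near $\overline A\cap\Omega$, and $\Id_A-\Id_{F\cap A}$ has compact support in $U$. Integration by parts gives
\begin{align*}
\int_U\chi_i\,dP(A,\cdot)-P(F\cap A,U)&\leq\int_U\bigl\langle\chi_i\xi,\,dD(\Id_A-\Id_{F\cap A})\bigr\rangle\\
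&=-\int_{(A\setminus F)\cap U}\ddiv(\chi_i\xi)\,d\mm\leq\int_U|\nabla_H\chi_i|\,d\mm.
\end{align*}
Since $P(A,N)=0$, we obtain $P(A,U)\leq P(F\cap A,U)$. The conclusion follows from \eqref{submod}.
\end{proof}

\section{Carnot groups with a degenerate direction}\label{sec:groups}

\begin{definition}[Defect]
Let $X\in V_1$ be a unit vector and let $X^\perp$ be its orthogonal complement in $V_1$. The \emph{defect} of $X$ is
$$
\kappa(X)=\dim V_2-\dim[X^\perp,X^\perp].
$$
\end{definition}

The defect depends only on the hyperplane $X^\perp$. Hence the existence of a direction with a given defect does not depend on the scalar product.

The model with defect $k$ is the step-2 group $\J_k=\R\times\R^k\times\R^k$ of $1$-jets of curves in $\R^k$. Its product and dilations are
\begin{equation}\label{law}
\begin{aligned}
(x,y,w)(x',y',w')&=(x+x',\,y+y',\,w+w'+x'y),\\
\delta_\rho(x,y,w)&=(\rho x,\rho y,\rho^2w).
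\end{aligned}
\end{equation}
The fields \eqref{frame} are left invariant, and we declare them orthonormal. The only nontrivial brackets are $[Y_j,X]=\partial_{w_j}$.

\begin{lemma}[Adapted coordinates]\label{lem:coord}
Let $1\leq k\leq\kappa(X)$. There are a surjective homomorphism $\pi:\G\to\J_k$ commuting with dilations, and an orthonormal basis $X,Y_1,\dots,Y_k,Z_1,\dots,Z_l$ of $V_1$, such that $d\pi$ maps $X$ and $Y_j$ to the fields \eqref{frame} and maps each $Z_i$ to $0$.
\end{lemma}

\begin{proof}
Choose a subspace $V'\subset V_2$ of codimension $k$ containing $[X^\perp,X^\perp]$. Since $V_2=[X^\perp,X^\perp]+[X^\perp,X]$, the map $Y\mapsto[Y,X]$ from $X^\perp$ to $V_2/V'$ is onto. Let $(Z_i)$ be an orthonormal basis of its kernel, and complete it by $Y_1,\dots,Y_k$ to an orthonormal basis of $X^\perp$. Then ${\rm span}\{Z_i\}\oplus V'\oplus V_3\oplus\cdots$ is a graded ideal. The quotient has basis $X,Y_j,[Y_j,X]$ and no other nontrivial brackets, so it is the Lie algebra of $\J_k$.
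\end{proof}

The map $\pi$ is linear in exponential coordinates. Hence $\G$ has global smooth coordinates $(x,y,w,\zeta)$, with $\zeta\in\R^{n-2k-1}$, in which $\pi$ forgets $\zeta$. A condition on $(x,y,w)$ will be read as defining a subset of $\G$. Left translations and dilations act on such subsets through \eqref{law}, and horizontal derivatives of functions of $(x,y,w)$ are computed with \eqref{frame}. The set $H=\{x>0\}$ is the vertical halfspace with inner normal $X$.

\subsection{Examples}

\begin{example}[{\it Jet groups}]
In $\J_k$ the hyperplane $X^\perp$ is abelian, so $\kappa(X)=k$. The group $\J_{10}$ has step $2$, rank $11$ and dimension $21$.
\end{example}

\begin{example}[{\it Free groups}]
In a group of rank $m$, every direction satisfies $\kappa(X)\geq\dim V_2-\binom{m-1}{2}$. In a free Carnot group of rank $m$ and step at least $2$, every direction has defect $m-1$.
\end{example}

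\begin{example}[{\it Heisenberg groups}]
Every direction has defect $1$ in the first Heisenberg group, and defect $0$ in the higher ones. The groups in which all directions have defect $0$ are the hypergenerated groups of \cite{LNPV}. In step $2$ they are the plentiful groups of \cite{PSV}.
\end{example}

\subsection{Mean curvature in adapted coordinates}

In the rest of this section $k\geq2$, and $\nabla$, $\nabla^2$, $\Delta$ act on the variable $y$ only, unless a subscript says otherwise. If $u=u(x,y,w)$ is smooth and $\nabla_Hu\neq0$, then $\ddiv(\nabla_Hu/|\nabla_Hu|)=\cM[u]/|\nabla_Hu|^3$, where
\begin{equation}\label{M}
\begin{aligned}
\cM[u]={}&(Xu)^2\Delta u-Xu\,\bigl\langle\nabla u,(X\nabla+\nabla X)u\bigr\rangle+|\nabla u|^2XXu\\
&+|\nabla u|^2\Delta u-\nabla^2u(\nabla u,\nabla u).
\end{aligned}
\end{equation}
The reflection $\iota(x,y,w)=(-x,y,-w)$ changes the sign of $X$ and preserves each $Y_j$. Therefore
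\begin{equation}\label{refl}
\cM[u\circ\iota]=\cM[u]\circ\iota.
\end{equation}

We work in the open cone $C=\{y\cdot w>0\}$. There we define $r>0$, $L>0$, a unit vector $e$, a vector $v\perp e$ and $T\geq0$ by
$$
y=re,\qquad w=Lr\,(e+v),\qquad T=|v|^2.
$$
Thus $y\cdot w=Lr^2$ and $|w|^2=L^2r^2(1+T)$. From $Xy=0$ and $Xw=y$ we obtain the following derivatives.
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccc}
u&\log r&\log(y\cdot w)&\log|w|\\\hline
L\,Xu&0&1&1/(1+T)\\
r\,\nabla u&e&e+v&0\\
L^2\,XXu&0&-1&(T-1)/(1+T)^2\\
rL\,(X\nabla+\nabla X)u&0&e-2v&(e+v)/(1+T)\\
r^2\,\nabla^2u&I-2e\otimes e&-(e+v)\otimes(e+v)&0
\end{array}
\end{equation}

\subsection{The cubic cone}

The next result is not needed for the main theorem, but it shows that a construction based on $C$ requires a large defect.

\begin{theorem}\label{thm:cone}
Let $k\geq2$. The cone $C$ is a minimizer in $\J_k$ if and only if $k\geq9$.
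\end{theorem}

\begin{proof}
Let $k\geq9$ and $u=\log(y\cdot w)+2\log r$. By \eqref{table},
$$
r\nabla u=3e+v,\qquad r^2\Delta u=2k-5-T,\qquad r^4\,\nabla^2u(\nabla u,\nabla u)=-27-4T-T^2,
$$
while the derivatives involving $X$ are those of $\log(y\cdot w)$. Hence
$$
\cM[u]=\frac{2k-17}{r^2L^2}+\frac{18(k-1)+(2k-10)T}{r^4}>0.
$$
Each set $\{u>\tau\}$ is a smooth domain whose closure lies in $C$. It is a barrier by Lemma~\ref{lem:subcal}, with $\xi=\nabla_Hu/|\nabla_Hu|$. Taking the union over $\tau\in\Z$, we see that $C$ is a barrier, and by \eqref{refl} so is $\{y\cdot w<0\}$. The minimizer which separates them by Lemma~\ref{lem:sep} agrees with $C$ almost everywhere.

Now let $2\leq k\leq8$. In the coordinates $(x,y,t)$, where $t=w-xy$, we have $X=\partial_x$ and $Y_j=\partial_{y_j}-x\partial_{t_j}$. The perimeter of a smooth epigraph $\{x>\phi(y,t)\}$ is therefore
$$
\int\sqrt{1+|a(\phi)|^2}\,dy\,dt,\qquad a(\phi)=\nabla_y\phi-\phi\nabla_t\phi.
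$$
Over $\{y\neq0\}$, the cone $C$ is the epigraph of $\phi_0=-t\cdot y/r^2$. Put
$$
W=\nabla_y-\phi_0\nabla_t,\qquad\alpha=-\nabla_t\phi_0=y/r^2,\qquad t_\perp=t+\phi_0y.
$$
Then $t_\perp\perp y$ and $a_0:=a(\phi_0)=-t_\perp/r^2$. For $\vartheta\in C_c^\infty(\{y\neq0\})$ we have
$$
a(\phi_0+s\vartheta)=a_0+s(W\vartheta+\vartheta\alpha)-s^2\vartheta\nabla_t\vartheta.
$$
So $I(s)=\int\bigl(|a(\phi_0+s\vartheta)|^2-|a_0|^2\bigr)dy\,dt$ is a polynomial vanishing at $0$. After integration by parts, its coefficient of $s^2$ is
$$
I_2=\int\Bigl(|W\vartheta|^2+\vartheta^2(\ddiv_ta_0-\ddiv_y\alpha)\Bigr)dy\,dt=\int\Bigl(|W\vartheta|^2-\frac{2k-3}{r^2}\,\vartheta^2\Bigr)dy\,dt.
$$
Take $\vartheta=f(r)\chi(|t_\perp|^2)\chi(\phi_0/R)$, where $f\in C^\infty_c(0,\infty)$, $\chi\in C^\infty_c(\R)$ and $\chi(0)=1$. Since $W_jt_\perp=(a_0)_j\,y$, we have $W|t_\perp|^2=0$. Moreover $W\phi_0=a_0\perp y$, and $dt=r\,d\phi_0\,dt_\perp$ for fixed $y$. Thus, as $R\to\infty$,
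$$
I_2=cR\int_0^\infty\Bigl(f'(r)^2-\frac{2k-3}{r^2}f(r)^2\Bigr)r^k\,dr+O(1/R),\qquad c>0.
$$
The best constant in Hardy's inequality with weight $r^k$ is $(k-1)^2/4$, which is less than $2k-3$ for $2\leq k\leq8$. So $I_2<0$ for suitable $f$ and $R$, and then $I(s)<0$ for some $s$.

Set $\phi^\lambda(y,t)=\lambda(\phi_0+s\vartheta)(y,t/\lambda)$. This is a compactly supported perturbation of $\phi_0$, and $a(\phi^\lambda)(y,t)=\lambda\,a(\phi_0+s\vartheta)(y,t/\lambda)$. It changes the perimeter by $\frac12\lambda^{k+2}I(s)+O(\lambda^{k+4})$, which is negative for small $\lambda>0$.
\end{proof}

\subsection{A barrier inside a halfspace}

For $h\geq0$ define the open sets
\begin{equation}\label{Sh}
\begin{aligned}
S^+_h&=\bigl\{x>-h,\ \ 4(x+h)^2|y|\,(y\cdot w)>|w|^3\bigr\},\\
S^-_h&=\bigl\{x<h,\ \ -4(x-h)^2|y|\,(y\cdot w)>|w|^3\bigr\}.
\end{aligned}
\end{equation}
They are the left translates of $S^\pm:=S_0^\pm$ by $\exp(\mp hX)$, and $\iota$ exchanges them. Since $\pm\,y\cdot w>0$ on $S_h^\pm$, they are disjoint for every $h$. The Cauchy--Schwarz inequality gives
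\begin{equation}\label{width}
|w|<2(h\pm x)|y|\qquad\text{on }S^\pm_h.
\end{equation}
The following is the key step of the paper.

\begin{proposition}\label{prop:barrier}
If $k\geq10$, then $S^+_h$ and $S_h^-$ are barriers in $\G$.
\end{proposition}

\begin{proof}
We may take $h=0$. On $C$ define
$$
\psi=\frac{|w|^{3/2}}{2\sqrt{r\,(y\cdot w)}},\qquad u=x-\psi,
$$
so that $S^+=\{u>0\}$. The set $S^+$ is semialgebraic in the coordinates $(x,y,w,\zeta)$, hence it has locally finite Euclidean perimeter. Outside $N=\{w=0\}$, its closure lies in $C$ and its boundary is the smooth hypersurface $\{u=0\}$. We shall prove that
\begin{equation}\label{goal}
Xu>0\quad\text{and}\quad\cM[u]>0\qquad\text{in }C.
\end{equation}
Lemma~\ref{lem:subcal}, with $\xi=\nabla_Hu/|\nabla_Hu|$, then shows that $S^+$ is a barrier. By \eqref{refl}, the same argument applies to $S^-=\{u\circ\iota>0\}$.

Put
$$
z=\tfrac12(1+T)^{-1/4}\in(0,\tfrac12],\qquad\text{so that}\quad\psi=Lz(1+T).
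$$
We have $\log\psi=\frac32\log|w|-\frac12\log(y\cdot w)-\frac12\log r-\log2$. Table \eqref{table} gives
$$
X\log\psi=\frac{2-T}{2L(1+T)},\qquad\nabla\log\psi=-\frac1r\Bigl(e+\frac v2\Bigr),
$$
and then, by the chain rule,
\begin{align*}
Xu&=1-z+\frac{zT}2=:\Theta,\\
\nabla u&=\frac\psi r\Bigl(e+\frac v2\Bigr),\\
XXu&=-\frac{3z^2T(T+2)}{4\psi},\\
(X\nabla+\nabla X)u&=\frac z{2r}\bigl((2-T)e-3(1+T)v\bigr),\\
\nabla^2u&=\frac\psi{r^2}\Bigl(\frac12I-\frac52\,e\otimes e-e\otimes v-v\otimes e-\frac34\,v\otimes v\Bigr).
\end{align*}
In particular $Xu\geq1/2$. The two lines of \eqref{M} are equal to $\psi r^{-2}M_0$ and $\psi^3r^{-4}M_1$ respectively, where
\begin{align*}
M_0&=\Theta^2\Bigl(\frac{k-5}2-\frac{3T}4\Bigr)-\Theta z\Bigl(1-\frac{5T}4-\frac{3T^2}4\Bigr)-\frac34z^2T(T+2)\Bigl(1+\frac T4\Bigr),\\
M_1&=\Bigl(1+\frac T4\Bigr)\Bigl(\frac{k-5}2-\frac{3T}4\Bigr)+2+\frac{7T}8+\frac{3T^2}{16}=\frac{k-1}2+\frac{(k-4)T}8.
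\end{align*}
Clearly $M_1>0$. To treat $M_0$, write $\Theta=\beta+s$ with $\beta=1-z$ and $s=zT/2$. Substituting $T=2s/z$, we get
$$
M_0=\frac{k-5}2\Theta^2-\Theta z+\frac52s\Theta-3sz-\frac92s^2-\frac{3s}{2z}(\Theta-s)^2,
$$
that is,
\begin{equation}\label{M0}
M_0=\frac{k-10}2\,\Theta^2+\beta\Bigl(\frac{5\beta}2-z\Bigr)+s\Bigl(\frac s2+\frac{15\beta}2-4z-\frac{3\beta^2}{2z}\Bigr).
\end{equation}
The first term is nonnegative, and the second is positive because $z\leq\frac12\leq\beta$. For the third, let $\lambda=1/(2z)\geq1$. Then $T=\lambda^4-1$ and $s=(\lambda^4-1)/(4\lambda)$, so the last parenthesis in \eqref{M0} equals
$$
\frac{\lambda^4-24\lambda^2+84\lambda-53}{8\lambda}=\frac{(\lambda-1)^4+(\lambda-1)(4\lambda^2-26\lambda+62)+8}{8\lambda}.
$$
This is positive, since $4\lambda^2-26\lambda+62$ has no real zeros. Hence $M_0>0$, and \eqref{goal} is proved.
\end{proof}

\section{The singularity theorem}\label{sec:main}

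Throughout this section we assume the following.
\begin{itemize}
\item[(A1)] $\G$ is a Carnot group, $V_1$ carries any scalar product, and $X\in V_1$ is a unit vector with $\kappa(X)\geq10$.
\item[(A2)] $10\leq k\leq\kappa(X)$, and $\pi=(x,y,w):\G\to\J_k$ is given by Lemma~\ref{lem:coord}.
\end{itemize}
Recall that $H=\{x>0\}$ and $C=\{y\cdot w>0\}$. We denote by $\Omega_*$ the cylinder $\{|y|<2\}$. It contains $\overline B_1$, because $y$ is $1$-Lipschitz. For $K\subset\R^k$ we set
$$
\Pi_K=\{x=0,\ |y|<2,\ w\in K\}.
$$

\begin{theorem}\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}.
\begin{itemize}
\item[$(a)$] There is a minimizer $E$ in the whole of $\G$ such that
$$
\{x>1\}\subset E\subset\{x\geq-1\},\qquad\{|x|<1,\ y=w=0\}\subset\Sing(E).
$$
At each point of $\{|x|<1,\ y=w=0\}$ the blowup of $E$ is $C$.

\item[$(b)$] Let $K\subset\R^k$ be a nonempty closed set with empty interior, and let $0<\eps\leq1/4$. There is a minimizer $E$ in $\Omega_*$, equal to $H$ in $\Omega_*\cap\{|x|>\eps\}$, such that
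$$
\Pi_K\subset\Sing(E)\cap\cF E.
$$
At each point of $\Pi_K$ the blowup of $E$ is $H$, and $P(E,\Gamma)\geq P(H,\Gamma)$ for every Borel set $\Gamma\subset\Pi_K$.

\item[$(c)$] For every $\eta>0$, one can choose $K$ and $\eps<\eta$ in $(b)$ so that
$$
P\bigl(E,\Sing(E)\cap B_1\bigr)>(1-\eta)P(E,B_1),\qquad\int_{B_1}|\nu_E-X|^2\,dP(E,\cdot)<\eta.
$$
\end{itemize}
\end{theorem}

\begin{remark}
Let $E$ be as in $(a)$. The boundary of the entire minimizer $\delta_\rho E$ lies in $\{|x|\leq\rho\}$, and by \eqref{excess} its excess in $B_1$ tends to $0$ as $\rho\downarrow0$. Yet the identity is a singular point for every $\rho$. So no smallness condition on height and excess implies regularity.
\end{remark}

\begin{remark}
The proof of $(b)$ shows that each point of $\Pi_K$ is a limit of points at which the blowup is $C$. Those points are not in $\cF E$, by Lemma~\ref{lem:comp} and because the horizontal normal of $C$ is not constant. Thus the reduced boundary of a minimizer need not be open in $\partial E$.
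\end{remark}

Section~\ref{sec:interlock} describes the singularity forced by one pair of barriers and proves $(a)$. The set in $(b)$ is constructed in Section~\ref{sec:many}. Its perimeter is estimated in Section~\ref{sec:measure}, which completes the proofs of $(b)$ and $(c)$.

\subsection{Interlocked barriers}\label{sec:interlock}

We use singular homology with coefficients in $\Z_2$, and Alexander duality in the following form \cite[Chapter~VIII, \S7]{Dold}. If $U\subset\R^n$ is open and $\Sigma$ is closed in $U$, then
\begin{equation}\label{duality}
H_j(U,U\setminus\Sigma)\cong\check H^{n-j}_c(\Sigma),
\end{equation}
where the right side is \v Cech cohomology with compact supports.

\begin{lemma}\label{lem:sing}
Let $\Omega\subset\G$ be open, let $h>0$, and suppose that $S_h^+\cap\Omega\subset E\subset\Omega\setminus S_h^-$. Let $g\in\Omega$ satisfy $\pi(g)=(a,0,0)$ with $|a|<h$. Then the blowup of $E$ at $g$ is $C$, and $g\in\Sing(E)$.
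\end{lemma}

\begin{proof}
By \eqref{law} and \eqref{Sh},
$$
\delta_{1/\rho}(g^{-1}S^\pm_h)=S^\pm_{(h\pm a)/\rho}.
$$
As $\rho\downarrow0$ these sets increase to $\{\pm\,y\cdot w>0\}$. Since $\{y\cdot w=0\}$ is a null set, the blowup of $E$ is $C$. In particular $g\in\partial E$.

Fix $0<\lambda<h-|a|$, and let $U\subset\Omega\cap\{|x|<h-\lambda\}$ be any open neighborhood of $g$. In $U$ we have $h\pm x>\lambda$. By \eqref{Sh}, the points of $U$ with $y\neq0$ and $w=\pm\lambda y$ belong to $S_h^\pm$, hence to $E^\pm$. Thus $U\cap\{w=-\lambda y\}$ lies in the closure of $E^-$, and it does not meet $E^+$. We obtain a continuous map
$$
\Phi:U\cap E^+\to\R^k\setminus\{0\},\qquad\Phi=w+\lambda y.
$$
For small $\rho>0$, the $(k-1)$-sphere
$$
\Sigma_\rho=\bigl\{(a,y,\lambda y,\zeta(g)):\ |y|=\rho\bigr\}
$$
lies in $U\cap E^+$, and $\Phi$ maps it homeomorphically onto a sphere centered at $0$. So its class in $H_{k-1}(U\cap E^+)$ is nonzero. As $U\setminus\partial E$ is the disjoint union of the open sets $U\cap E^\pm$, its class in $H_{k-1}(U\setminus\partial E)$ is nonzero too. On the other hand, for small $\rho$ the sphere $\Sigma_\rho$ lies in a coordinate ball contained in $U$, so it bounds in $U$. The exact sequence of the pair gives
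\begin{equation}\label{nonzero}
H_k(U,U\setminus\partial E)\neq0.
\end{equation}

If $g\notin\Sing(E)$, we can choose $U$ so that $U\cap\partial E$ is homeomorphic to $\R^{n-1}$. By \eqref{duality}, the group in \eqref{nonzero} is then $\check H_c^{n-k}(\R^{n-1})$, which vanishes because $k\neq1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(a)$]
The halfspaces $\{\pm x>1\}$ are barriers, by Lemma~\ref{lem:subcal} with $\xi=\pm X$. By Proposition~\ref{prop:barrier}, so are
$$
A^+=\{x>1\}\cup S_1^+,\qquad A^-=\{x<-1\}\cup S_1^-.
$$
These are disjoint, since $S_1^+\subset\{x>-1\}$, $S_1^-\subset\{x<1\}$ and $S_1^+\cap S^-_1=\emptyset$. Apply Lemma~\ref{lem:sep} with $\Omega=\G$, and then Lemma~\ref{lem:sing}.
\end{proof}

\subsection{Accumulation of singular points}\label{sec:many}

Let $K$ and $\eps$ be as in Theorem~\ref{thm:main}$(b)$. Set
$$
d(w)=\min\{1,{\rm dist}(w,K)\},\qquad A_0^\pm=\{\pm x>\eps d(w)\}.
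$$
The sets $A_0^\pm$ are Euclidean Lipschitz domains. Where $d$ is differentiable,
$$
\nabla_H\bigl(\pm x-\eps d(w)\bigr)=(\pm1-\eps\,y\cdot\nabla_wd)\,X,
$$
and $|\eps\,y\cdot\nabla_wd|\leq1/2$ in $\Omega_*$. So the inner normal of $A_0^\pm$ is $\pm X$ in $\Omega_*$. By Lemma~\ref{lem:subcal}, both sets are barriers in $\Omega_*$.

Choose a sequence $(b_j,c_j')_{j\geq1}$ in $\{b\in\R^k:|b|<2\}\times K$, all of whose tails are dense in that set. As $K$ has empty interior, there are distinct points $c_j\notin K$ with $|c_j-c_j'|<1/j$. They accumulate only on $K$, so
$$
\rho_j:={\rm dist}\bigl(c_j,\ K\cup\{c_i:i\neq j\}\bigr)\in(0,1).
$$
Choose $g_j\in\G$ with $\pi(g_j)=(0,b_j,c_j)$, and put
$$
h_j=\eps\rho_j/100,\qquad A_j^\pm=g_jS^\pm_{h_j},\qquad A^\pm=\bigcup_{j\geq0}A_j^\pm.
$$
By Proposition~\ref{prop:barrier}, $A^+$ and $A^-$ are barriers in $\Omega_*$.

\begin{lemma}\label{lem:disjoint}
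The sets $A^+$ and $A^-$ do not meet in $\Omega_*$.
\end{lemma}

\begin{proof}
By \eqref{law}, $(0,b,c)^{-1}(x,y,w)=(x,y-b,w-c-xb)$. In $\Omega_*$ we have $|y-b_j|<4$, so \eqref{width} gives, for $j\geq1$,
\begin{equation}\label{local}
\pm x>-h_j,\qquad|w-c_j|<8(h_j\pm x)+2|x|\qquad\text{on }A_j^\pm\cap\Omega_*.
\end{equation}
Suppose that some point of $\Omega_*$ lies in $A_i^+\cap A_j^-$. Then $i\neq j$, since $A_j^+\cap A_j^-=\emptyset$ for every $j\geq0$.

If $i,j\geq1$, then $-h_i<x<h_j$. Adding the two estimates \eqref{local}, we get
$$
|c_i-c_j|<8(h_i+h_j)+4|x|<12(h_i+h_j).
$$
This is impossible, because $h_i$ and $h_j$ are at most $|c_i-c_j|/100$.

If $j=0$, then $-h_i<x<-\eps d(w)\leq0$, and \eqref{local} gives $|w-c_i|<8h_i<\rho_i/2$. Hence $\eps d(w)>\eps\rho_i/2>h_i$, which is again a contradiction. The case $i=0$ is symmetric.
\end{proof}

From now on, $E$ is a minimizer in $\Omega_*$ which separates $A^+$ from $A^-$, as in Lemma~\ref{lem:sep}. Since $d\leq1$, it agrees with $H$ where $|x|>\eps$. Lemma~\ref{lem:sing}, applied to $g_j^{-1}E$, shows that the whole fiber $\pi^{-1}(0,b_j,c_j)$ is contained in $\Sing(E)$. The closure of the union of these fibers contains $\Pi_K$, and $\Sing(E)$ is closed in $\Omega_*$. Therefore
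\begin{equation}\label{PiSing}
\Pi_K\subset\Sing(E).
\end{equation}

\subsection{The perimeter of the singular set}\label{sec:measure}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(b)$]
In view of \eqref{PiSing}, it remains to find the blowups along $\Pi_K$ and to estimate the perimeter there.

Let $g\in\Pi_K$, with $\pi(g)=(0,b,c)$, and let $\pi(g')=(x',y',w')$ with $x'\neq0$. At the point $g\,\delta_\rho g'$ we have $x=\rho x'$ and $w=c+\rho x'b+\rho^2w'$. Since $c\in K$, for small $\rho$ this point lies in $\Omega_*$ and satisfies
$$
\eps d(w)\leq\tfrac12\rho|x'|+\eps\rho^2|w'|<|x|.
$$
So it belongs to $A_0^+$ if $x'>0$, and to $A_0^-$ if $x'<0$. By dominated convergence, the blowup of $E$ at $g$ is $H$. Then \eqref{excess}, applied to the rescaled sets, shows that $g\in\cF E$.

Next, let $\Pi=\{x=0\}$ and $\mu=P(H,\cdot)$. We identify $\Pi\times\R$ with $\G$ through $(q,s)\mapsto q\exp(sX)$. Then $X=\partial_s$, the Haar measure is $d\mu(q)\,ds$, and
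$$
x=s,\qquad y=y(q),\qquad w=w(q)+s\,y(q).
$$
In particular $\Omega_*=(\Pi\cap\Omega_*)\times\R$. The function $\Id_E-\Id_H$ vanishes for $|s|>\eps$. Hence the projection of the measure $\partial_s(\Id_E-\Id_H)$ on $\Pi\cap\Omega_*$ is zero, that is,
\begin{equation}\label{flux}
X\Id_E(\Gamma\times\R)=\mu(\Gamma)\qquad\text{for all Borel sets }\Gamma\Subset\Pi\cap\Omega_*.
\end{equation}
Suppose in addition that $\Gamma\subset\Pi_K$. If $q\in\Gamma$ and $s\neq0$, then at $(q,s)$ we have $\eps d(w)\leq2\eps|s|<|x|$. So $(q,s)$ lies in the open set $A_0^+\cup A_0^-$, which carries no perimeter of $E$. Thus \eqref{flux} gives
$$
P(E,\Gamma)\geq X\Id_E(\Gamma)=\mu(\Gamma).
$$
An arbitrary Borel subset of $\Pi_K$ is an increasing union of such sets $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(c)$]
For $0<\eps\leq1/4$, let $K_\eps$ be the complement of a dense open subset of $\R^k$ of Lebesgue measure less than $\eps$. Let $E_\eps$ be the minimizer given by $(b)$ for $K_\eps$ and $\eps$. As $\eps\downarrow0$ we have $E_\eps\to H$ in $L^1_{\rm loc}(\Omega_*)$. By \eqref{excess}, the excess of $E_\eps$ in $B_1$ tends to $0$, and
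$$
P(E_\eps,B_1)\to\mu(B_1)>0.
$$
The measure $\mu$ has a smooth density in the coordinates $(y,w,\zeta)$ of $\Pi$. Hence, by $(b)$,
$$
P\bigl(E_\eps,\Sing(E_\eps)\cap B_1\bigr)\geq\mu(\Pi_{K_\eps}\cap B_1)\to\mu(B_1).
$$
Both inequalities in $(c)$ therefore hold once $\eps$ is small enough.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AGM} L.~Ambrosio, R.~Ghezzi, and V.~Magnani. BV functions and sets of finite perimeter in sub-Riemannian manifolds. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32:489--517, 2015.

\bibitem{AKL} L.~Ambrosio, B.~Kleiner, and E.~Le Donne. Rectifiability of sets of finite perimeter in Carnot groups: existence of a tangent hyperplane. {\em J. Geom. Anal.}, 19:509--540, 2009.

\bibitem{BDG} E.~Bombieri, E.~De Giorgi, and E.~Giusti. Minimal cones and the Bernstein problem. {\em Invent. Math.}, 7:243--268, 1969.

\bibitem{CHY} J.-H.~Cheng, J.-F.~Hwang, and P.~Yang. Existence and uniqueness for $p$-area minimizers in the Heisenberg group. {\em Math. Ann.}, 337:253--293, 2007.

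\bibitem{DG55} E.~De Giorgi. Nuovi teoremi relativi alle misure $(r-1)$-dimensionali in uno spazio ad $r$ dimensioni. {\em Ricerche Mat.}, 4:95--113, 1955.

\bibitem{DG61} E.~De Giorgi. {\em Frontiere orientate di misura minima}. Seminario di Matematica della Scuola Normale Superiore di Pisa, 1960--61.

\bibitem{DPP} G.~De Philippis and E.~Paolini. A short proof of the minimality of Simons cone. {\em Rend. Semin. Mat. Univ. Padova}, 121:233--241, 2009.

\bibitem{Dold} A.~Dold. {\em Lectures on algebraic topology}. Springer, 1972.

\bibitem{FSSC96} B.~Franchi, R.~Serapioni, and F.~Serra Cassano. Meyers--Serrin type theorems and relaxation of variational integrals depending on vector fields. {\em Houston J. Math.}, 22:859--890, 1996.

\bibitem{FSSC01} B.~Franchi, R.~Serapioni, and F.~Serra Cassano. Rectifiability and perimeter in the Heisenberg group. {\em Math. Ann.}, 321:479--531, 2001.

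\bibitem{FSSC03} B.~Franchi, R.~Serapioni, and F.~Serra Cassano. On the structure of finite perimeter sets in step 2 Carnot groups. {\em J. Geom. Anal.}, 13:421--466, 2003.

\bibitem{GN} N.~Garofalo and D.-M.~Nhieu. Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces. {\em Comm. Pure Appl. Math.}, 49:1081--1144, 1996.

\bibitem{LNPV} E.~Le Donne, L.~Nalon, N.~Paddeu, and S.~Verzellesi. Hypergenerated Carnot groups. arXiv:2503.24161.

\bibitem{Mir} M.~Miranda, Jr. Functions of bounded variation on ``good'' metric spaces. {\em J. Math. Pures Appl.}, 82:975--1004, 2003.

\bibitem{Monti} R.~Monti. Lipschitz approximation of $\mathbb H$-perimeter minimizing boundaries. {\em Calc. Var. Partial Differential Equations}, 50:171--198, 2014.

\bibitem{MS} R.~Monti and G.~Stefani. Improved Lipschitz approximation of $H$-perimeter minimizing boundaries. {\em J. Math. Pures Appl.}, 108:372--398, 2017.

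\bibitem{MV} R.~Monti and D.~Vittone. Height estimate and slicing formulas in the Heisenberg group. {\em Anal. PDE}, 8:1421--1454, 2015.

\bibitem{NGR} S.~Nicolussi Golo and M.~Ritor\'e. Area-minimizing cones in the Heisenberg group $\mathbb H^1$. arXiv:2008.04027.

\bibitem{Pauls} S.~D.~Pauls. H-minimal graphs of low regularity in $\mathbb H^1$. {\em Comment. Math. Helv.}, 81:337--381, 2006.

\bibitem{PSV} A.~Pinamonti, G.~Stefani, and S.~Verzellesi. Lipschitz approximation of almost $\mathbb G$-perimeter minimizing boundaries in plentiful groups. arXiv:2312.15473.

\bibitem{Rit} M.~Ritor\'e. Examples of area-minimizing surfaces in the sub-Riemannian Heisenberg group $\mathbb H^1$ with low regularity. {\em Calc. Var. Partial Differential Equations}, 34:179--192, 2009.

\bibitem{SC} F.~Serra Cassano. Some topics of geometric measure theory in Carnot groups. In {\em Geometry, analysis and dynamics on sub-Riemannian manifolds, Vol.~I}. European Mathematical Society, 2016.

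\bibitem{Ver} S.~Verzellesi. Blow-ups and rectifiability of sets of finite perimeter in Carnot groups. arXiv:2612.39469.

\end{thebibliography}}

\end{document}
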